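\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[capitalize]{cleveref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mad}{\mathrm{mad}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\cut}{\mathrm{maxcut}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Trelax}{T_{\mathrm{relax}}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}

\title{A Computational Phase Transition at the Kesten--Stigum Threshold\\ for Random Independent Sets on Near-Forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

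\begin{document}
\maketitle

\begin{abstract}
On graphs of bounded degree, approximating the hard-core partition function becomes NP-hard at the tree uniqueness threshold. On trees the Glauber dynamics stays fast far beyond uniqueness. Efthymiou, Hayes, \v{S}tefankovi\v{c} and Vigoda proved an $O(n)$ relaxation time on all trees for fugacity $\lambda\le1.3$, and Chen, Yang, Yin and Zhang reached $\lambda<e^2$. The limit of this behavior is expected to come from reconstruction. Since counting on trees is easy at every fugacity, that limit has had no meaning for computational complexity.

We show that it is a computational phase transition. Let $\lambda_*=(500+225\sqrt5)/64\approx15.674$ be the Kesten--Stigum threshold of the $5$-ary tree. For every $\lambda<\lambda_*$ there is an $\eps>0$ such that the Glauber dynamics has relaxation time $O(n)$ on all graphs of maximum average degree below $2+\eps$, with no restriction on the maximum degree. This gives an FPRAS. For every $\lambda\ge\lambda_*$ and every $\eps>0$, it is NP-hard to approximate the partition function of such graphs, even within an exponential factor. The upper bound lifts an $\ell_2$ decay of correlations from forests to graphs with cycles. The lower bound turns the divergence of the variance at the Kesten--Stigum point into phase coexistence.
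\end{abstract}

\section{Introduction}

This paper asks when one can efficiently sample independent sets of a graph that is close to a forest. For a graph $G=(V,E)$ and a fugacity $\lambda>0$, the hard-core model is the distribution $\mu(I)=\lambda^{|I|}/Z_G$ on the independent sets $I$ of $G$. The normalizing constant $Z_G$ is the partition function. The two basic tasks are to sample from $\mu$ and to approximate $Z_G$, in time polynomial in $n=|V|$.

The standard sampler is the Glauber dynamics. One step picks a uniformly random vertex and redraws its state from $\mu$, given the states of all other vertices. We measure convergence by the relaxation time, which is the inverse spectral gap, and by the mixing time. A relaxation time of order $n$ is the best possible.

We measure closeness to a forest by the \emph{maximum average degree} $\mad(G)$, the maximum of $2|E(H)|/|V(H)|$ over nonempty subgraphs $H$. Forests have $\mad(G)<2$. For any $\eps>0$, the graphs with $\mad(G)<2+\eps$ include all forests, all planar graphs of large enough girth, and long subdivisions of arbitrary graphs. Their degrees are unbounded and their treewidth can be linear in $n$. Let
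\[
\lambda_*=\frac{5^{5/2}}{(\sqrt5-1)^6}=\frac{500+225\sqrt5}{64}=15.6736\ldots
\]
Our main results are the following two theorems.

\begin{theorem}\label{thm:fast}
For every $\lambda<\lambda_*$ there are $\eps,C>0$ such that, on every $n$-vertex graph $G$ with $\mad(G)<2+\eps$, the Glauber dynamics at fugacity $\lambda$ has relaxation time at most $Cn$.
\end{theorem}

\begin{theorem}\label{thm:hard}
For every $\lambda\ge\lambda_*$ and every $\eps>0$ there are $\Delta,c>0$ with the following properties. Let $\mathcal G$ be the class of graphs with $\mad(G)<2+\eps$, girth at least $1/\eps$ and maximum degree at most $\Delta$.
\begin{enumerate}
\item[(a)] It is NP-hard to approximate $Z_G$ within a factor $e^{cn}$ for $n$-vertex graphs $G\in\mathcal G$.
\item[(b)] For infinitely many $n$, some bipartite $n$-vertex graph in $\mathcal G$ has relaxation time at least $e^{cn}$.
\end{enumerate}
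\end{theorem}

Together the theorems decide every fugacity, including the critical one.

\begin{corollary}\label{cor:main}
Fix $\lambda>0$.
\begin{enumerate}
\item[(a)] Suppose that $\lambda$ is rational and $\mathrm{NP}\ne\mathrm{RP}$. There is an $\eps>0$ for which $Z_G$ has an FPRAS on graphs with $\mad(G)<2+\eps$ if and only if $\lambda<\lambda_*$.
\item[(b)] The relaxation time is $O(n)$ on all trees if and only if $\lambda<\lambda_*$.
\item[(c)] In the setting of \cref{thm:fast} the mixing time is $O(n^2)$, and it is $O(n\log n)$ if the maximum degree is bounded.
\end{enumerate}
\end{corollary}

The constant $\lambda_*$ comes from the reconstruction problem. On the $d$-ary tree, generate an independent set from the root downward: a vertex whose parent is unoccupied becomes occupied with probability $p$. This is a hard-core measure with fugacity $p/(1-p)^{d+1}$. The bound of Kesten and Stigum~\cite{KS66} says that when $dp^2>1$, the number of occupied vertices at a deep level carries information about the root. Equality $dp^2=1$ corresponds to the fugacity $d^{d/2}/(\sqrt d-1)^{d+1}$. For $d=2,3,4,5,6$ this is about $28.1$, $18.1$, $16$, $15.7$ and $16.1$, and $\lambda_*$ is the value at $d=5$.

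For graphs of maximum degree $\Delta$ the relevant threshold is a different one, namely the uniqueness threshold $\lambda_c(\Delta)\sim e/\Delta$ of the regular tree. Below it there is an FPTAS, due to Weitz~\cite{Wei06}, and the Glauber dynamics mixes optimally~\cite{ALO20,CLV21}. Mixing is still polynomial at the threshold~\cite{CCYZ25}. Above it the dynamics can be exponentially slow~\cite{MWW09}, and approximation is NP-hard by work of Sly~\cite{Sly10}, Sly and Sun~\cite{SS14}, and Galanis, \v{S}tefankovi\v{c} and Vigoda~\cite{GSV16}. Reconstruction appears in algorithms for \emph{random} graphs, see for example~\cite{NR26}. We are not aware of an earlier \emph{worst-case} computational threshold for the hard-core model that lies at a Kesten--Stigum point.

On trees, the link between mixing and reconstruction goes back to Berger, Kenyon, Mossel and Peres~\cite{BKMP}. For the hard-core model, Martinelli, Sinclair and Weitz~\cite{MSW} showed that complete regular trees mix optimally at all fugacities. Restrepo, \v{S}tefankovi\v{c}, Vera, Vigoda and Yang~\cite{RSVVY} found boundary conditions that cause a polynomial slowdown at large fugacity. Every tree mixes in polynomial time, by Eppstein and Frishberg~\cite{EF22}. Our starting point is the paper of Efthymiou, Hayes, \v{S}tefankovi\v{c} and Vigoda~\cite{EHSV}. They proved an $O(n)$ relaxation time on all trees for $\lambda\le1.3$, and proposed that the true threshold is governed by reconstruction. Chen, Yang, Yin and Zhang~\cite{CYYZ} placed this threshold between $e^2$ and $28.15$. \cref{cor:main}(b) locates it, and \cref{thm:fast,thm:hard} show that it separates tractability from NP-hardness as soon as a few cycles are allowed.

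Our upper bound uses spectral independence~\cite{ALO20}. Beyond uniqueness the total influence of a vertex is unbounded, so the usual reduction to the self-avoiding walk tree does not apply. Instead we show that on forests, covariances decay exponentially in operator norm. A graph with small maximum average degree is a forest plus a set of edges that are far apart. By the decay, the endpoints of different extra edges are almost independent. A local criterion of Chen, Chen, Chen, Yin and Zhang~\cite{CCCYZ} then gives a spectral gap for their joint law, and we lift this gap to the whole graph.

For the lower bound we use a critical $5$-ary tree as an amplifier. The variance per leaf of its number of occupied leaves grows with the height. Hence an arbitrarily weak attraction between the leaves of many copies creates two coexisting phases, and such an attraction can be sent along a long path. As in~\cite{Sly10}, the two phases then encode MAX-CUT. In place of a second moment calculation we use an inequality of Ruozzi~\cite{Ruo12}.

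\cref{sec:prelim} collects definitions and the two external results that we need. \cref{sec:variance} derives \cref{thm:fast} from estimates for forests, which are proved in \cref{sec:SI}. \cref{sec:hard} proves \cref{thm:hard}, and \cref{sec:cor} proves \cref{cor:main}.

\begin{remark}
In \cref{thm:fast}, $\eps$ tends to $0$ as $\lambda$ approaches $\lambda_*$. Thus $\lambda_*$ is the threshold in the limit $\eps\to0$, and we do not determine the threshold for a fixed $\eps$. We also do not prove $O(n\log n)$ mixing for unbounded degrees.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Standard Definitions}

The Glauber dynamics is reversible. Its transition matrix is an average of projections, so its eigenvalues are nonnegative. The relaxation time $\Trelax$ is the reciprocal of the gap between the two largest eigenvalues. The mixing time $\Tmix$ is the number of steps needed to come within total variation distance $1/(2e)$ of $\mu$ from every start. We have
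\begin{equation}\label{eq:mix}
\Tmix=O\bigl(\Trelax\cdot\log(2e/\min\nolimits_I\mu(I))\bigr).
\end{equation}
Logarithms are natural. We write $\HH$ for entropy, $\HH(m)$ for the entropy of the law $\mathrm{Ber}(m)$, and $\KL$ for relative entropy.

\subsection{Gibbs Distributions and Variance}

We sometimes allow fugacities $\lambda_v$ that depend on the vertex, so that $\mu(I)\propto\prod_{v\in I}\lambda_v$. Let $X\sim\mu$, let $x_v=\one\{v\in X\}$, and let $\mu_v=\E x_v$. If all fugacities are at most $\lambda$, then $1-\mu_v\ge1/(1+\lambda)$. For $a\in\mathbb R^V$ put $\|a\|^2=\sum_v\mu_va_v^2$. The Dirichlet form is
\[
\Dir(f)=\E\sum_{v\in X}\bigl(f(X)-f(X-v)\bigr)^2 .
\]
When all fugacities equal $\lambda$, the expected conditional variances of $f$ at single vertices sum to $\Dir(f)/(1+\lambda)$. Therefore
\begin{equation}\label{eq:relax}
\Trelax=(1+\lambda)\,n\,\sup_f\frac{\Var f}{\Dir(f)},
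\end{equation}
where the supremum is over nonconstant $f$.

We use the following duality twice. For random variables $g_i$ and weights $w_i>0$,
\begin{equation}\label{eq:dual}
\Var\Bigl(\sum_ia_ig_i\Bigr)\le\eta\sum_iw_ia_i^2\ \text{ for all }a
\quad\Longrightarrow\quad
\sum_i\frac{\Cov(f,g_i)^2}{w_i}\le\eta\,\Var f\ \text{ for all }f.
\end{equation}
To see this, take $a_i=\Cov(f,g_i)/w_i$ and apply the Cauchy--Schwarz inequality to $\Cov(f,\sum_ia_ig_i)$.

\subsection{Two Known Results}

The first result is \cite[Theorem~1.9]{CCCYZ}, in the form given by G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller~\cite[Theorem~1.2]{GJM}. Their proof adapts an argument of Kondratiev, Kuna and Ohlerich~\cite{KKO}.

\begin{lemma}\label{lem:bochner}
Let $\nu$ be a distribution whose support is a downward-closed family of subsets of a finite set $U$. For $J$ in the support, let $c_u(J)=\nu(J+u)/\nu(J)$ if $u\notin J$, and $c_u(J)=0$ if $u\in J$. Suppose that $\delta\in(0,1)$ and that for all such $J$ and all $h\in\mathbb R^U$,
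\[
\sum_{u,v}c_v(J)\bigl(c_u(J+v)-c_u(J)\bigr)h_uh_v\le(1-\delta)\sum_uc_u(J)h_u^2,
\]
where terms with $c_v(J)=0$ are omitted. Then $\delta\,\Var_\nu\, g\le\E_{J\sim\nu}\sum_uc_u(J)(g(J+u)-g(J))^2$ for all $g$.
\end{lemma}

A function $\psi\ge0$ on a Boolean cube is log-supermodular if $\psi(x\vee y)\psi(x\wedge y)\ge\psi(x)\psi(y)$ for all $x,y$. Marginals of log-supermodular functions are log-supermodular, by the four functions theorem. The second result is Ruozzi's Bethe lower bound~\cite[Corollary~4.2]{Ruo12}.

\begin{lemma}\label{lem:bethe}
Let $Z=\sum_{x}\prod_i\phi_i(x_i)\prod_B\psi_B(x_B)$, where the $x_i$ are Boolean, all factors are positive, and each $\psi_B$ is log-supermodular. Let $\tau_i$ be laws on $\{0,1\}$, and let $\tau_B$ be laws on $\{0,1\}^B$ with marginals $(\tau_i)_{i\in B}$. Then
\[
\log Z\ge\sum_i\bigl(\E_{\tau_i}\log\phi_i+\HH(\tau_i)\bigr)+\sum_B\Bigl(\E_{\tau_B}\log\psi_B-\KL\bigl(\tau_B\,\big\|\,{\textstyle\bigotimes_{i\in B}}\tau_i\bigr)\Bigr).
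\]
\end{lemma}

\section{Variance Factorization on Near-Forests}\label{sec:variance}

Here we prove \cref{thm:fast}. Fix $\lambda<\lambda_*$. We need two estimates for forests, which are proved in \cref{sec:SI}.

\begin{lemma}\label{lem:forest}
There are constants $C_0,K>0$ and $\rho\in(0,1)$, depending only on $\lambda$, such that the following hold on every forest at fugacity $\lambda$.
\begin{enumerate}
\item[(i)] $\Var f\le C_0\,\Dir(f)$ for all $f$.
\item[(ii)] If $s\ge1$ and the vertices in the support of $a$ have pairwise distance at least $2s$, then
\[
\Bigl|\sum_{v\ne w}a_va_w\Cov(x_v,x_w)\Bigr|\le6K^2\rho^s\|a\|^2 .
\]
\end{enumerate}
\end{lemma}

Call a set $M$ of edges \emph{$r$-separated} if endpoints of distinct edges of $M$ are always at distance at least $r$. The next lemma is a standard argument about long paths of degree-two vertices; compare~\cite{LO25}.

\begin{lemma}\label{lem:structure}
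Let $r\ge1$. If $\mad(G)<2+1/(3r)$, then $G$ has an $r$-separated edge set $M$ such that $G-M$ is a forest.
\end{lemma}

Fix an integer $s\ge1$ so large that $\zeta=24(1+\lambda)K^2\rho^s$ satisfies $(1+\lambda)\zeta\le1/2$. Put $r=2s+2$ and $\eps=1/(3r)$. Let $\mad(G)<2+\eps$, and take $M$ from \cref{lem:structure}.

Let $U$ be the set of endpoints of $M$. We call its elements \emph{terminals}. The only edges inside $U$ are those of the matching $M$. Let $\nu$ be the law of $J=X\cap U$. Given $J$, the set $X\setminus U$ follows the hard-core model on the forest $F_J=G-U-N(J)$. A subscript $J$ will indicate this conditioning.

A terminal $u$ is \emph{available} at $J$ if neither $u$ nor its partner in $M$ lies in $J$. For such $u$, let $A_u$ be the event that all neighbors of $u$ in $F_J$ are unoccupied, and let $P_u=\Pr_J(A_u)$. Write $u\perp v$ if $u$ and $v$ are available and lie on different edges of $M$. The main step is to show that these events are almost uncorrelated.

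\begin{lemma}\label{lem:cross}
For every $J$ and every real vector $h$ indexed by the available terminals,
\[
\Bigl|\sum_{u\perp v}h_uh_v\,\Cov_J(\one_{A_u},\one_{A_v})\Bigr|\le\zeta\sum_uP_uh_u^2 ,
\]
where the sum on the left is over ordered pairs.
\end{lemma}

We first deduce the theorem, and then prove \cref{lem:cross,lem:structure}. The last part of the deduction is a two-scale argument in the spirit of Otto and Reznikoff~\cite{OR07}.

\begin{proof}[Proof of \cref{thm:fast}]
We begin by checking the hypothesis of \cref{lem:bochner} for $\nu$. Since $\nu(J)\propto\lambda^{|J|}Z_{F_J}$, we have $c_u(J)=\lambda P_u$ for available $u$, and $c_u(J)=0$ otherwise. Only available terminals contribute to the quadratic form. If $u=v$, or if $u$ and $v$ are partners, then $c_u(J+v)=0$. These pairs contribute
\[
-\sum_{e\in M}\Bigl(\sum_{u\in e}c_u(J)h_u\Bigr)^2\le0 .
\]
If $u\perp v$, then $c_v(J)c_u(J+v)=\lambda^2\Pr_J(A_u\cap A_v)$, so the coefficient of $h_uh_v$ is $\lambda^2\Cov_J(\one_{A_u},\one_{A_v})$. By \cref{lem:cross}, these pairs contribute at most $\lambda\zeta\sum_uc_u(J)h_u^2$. So \cref{lem:bochner} applies with $\delta=1/2$. For $\bar f(J)=\E_Jf$ it gives
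\begin{equation}\label{eq:coarse}
\Var_\nu\bar f\le2\,\E_\nu\sum_{u\text{ available}}\lambda P_u\bigl(\bar f(J+u)-\bar f(J)\bigr)^2 .
\end{equation}

The law of $X$ given $X\cap U=J+u$ is the law of $X+u$ under $\Pr_J(\,\cdot\mid A_u)$. Hence
\[
\bar f(J+u)-\bar f(J)=\E_J\bigl[f(X+u)-f(X)\mid A_u\bigr]+\frac{\Cov_J(f,\one_{A_u})}{P_u}.
\]
Squaring and using Jensen's inequality,
\begin{equation}\label{eq:split}
\lambda P_u\bigl(\bar f(J+u)-\bar f(J)\bigr)^2\le2\lambda\,\E_J\bigl[\one_{A_u}(f(X+u)-f(X))^2\bigr]+2\lambda\frac{\Cov_J(f,\one_{A_u})^2}{P_u}.
\end{equation}
Sum the first term on the right over $u$ and average over $J$. The result is at most $2\Dir(f)$, because $\lambda\mu(I)=\mu(I+u)$ whenever $u$ can be added to $I$.

For the second term, expand $\Var_J(\sum_uh_u\one_{A_u})$. Pairs of terminals on the same edge of $M$ contribute at most $2\sum_uP_uh_u^2$. By \cref{lem:cross}, the other pairs contribute at most $\sum_uP_uh_u^2$. So \eqref{eq:dual} gives $\sum_u\Cov_J(f,\one_{A_u})^2/P_u\le3\Var_Jf$. Combining this with \eqref{eq:coarse} and \eqref{eq:split},
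\[
\Var_\nu\bar f\le4\Dir(f)+12\lambda\,\E_\nu\Var_Jf .
\]
Applying \cref{lem:forest}(i) to each $F_J$ gives $\E_\nu\Var_Jf\le C_0\Dir(f)$. By the law of total variance,
\begin{equation}\label{eq:poincare}
\Var f=\E_\nu\Var_Jf+\Var_\nu\bar f\le\bigl(4+(1+12\lambda)C_0\bigr)\Dir(f).
\end{equation}
The theorem follows from \eqref{eq:relax}.
\end{proof}

\begin{proof}[Proof of \cref{lem:cross}]
In this proof, marginals, covariances and the norm $\|\cdot\|$ refer to $F_J$. Let $N_u$ be the set of neighbors of $u$ in $F_J$. Since $G-M$ is a forest, each component of $F_J$ contains at most one vertex of $N_u$. For the same reason, if $u\perp v$ then at most one component meets both $N_u$ and $N_v$. Different components are independent. So $P_u=\prod_{w\in N_u}(1-\mu_w)$, and for $u\perp v$,
\begin{equation}\label{eq:linear}
\Cov(\one_{A_u},\one_{A_v})=P_uP_v\sum_{w\in N_u}\sum_{w'\in N_v}\frac{\Cov(x_w,x_{w'})}{(1-\mu_w)(1-\mu_{w'})}.
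\end{equation}
Indeed, the double sum has at most one nonzero term, and only the common component contributes to the ratio $\Pr_J(A_u\cap A_v)/(P_uP_v)$.

Let $U'$ be a set of available terminals with at most one on each edge of $M$. Put $a_w=P_uh_u/(1-\mu_w)$ for $u\in U'$ and $w\in N_u$, and $a_w=0$ elsewhere. The vertices in the support of $a$ have pairwise distance at least $r-2=2s$ in $F_J$. The quantity $P_u\sum_{w\in N_u}\mu_w/(1-\mu_w)$ is the probability that exactly one vertex of $N_u$ is occupied, so it is at most $1$. Therefore
\[
\|a\|^2=\sum_{u\in U'}P_u^2h_u^2\sum_{w\in N_u}\frac{\mu_w}{(1-\mu_w)^2}\le(1+\lambda)\sum_uP_uh_u^2 .
\]
By \eqref{eq:linear} and \cref{lem:forest}(ii), the sum in the statement, restricted to $u,v\in U'$, is at most $(\zeta/4)\sum_uP_uh_u^2$ in absolute value.

Now choose one endpoint of each edge of $M$ uniformly and independently, and let $U'$ consist of the chosen endpoints that are available. Each pair $u\perp v$ lies in $U'$ with probability $1/4$. Taking expectations proves the lemma.
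\end{proof}

\begin{proof}[Proof of \cref{lem:structure}]
We use induction on the number of vertices. If some vertex has degree at most one, delete it and keep the same $M$. If some component is a cycle, delete it and add one of its edges to $M$.

Otherwise $G$ is a subdivision of a multigraph $G_0$ of minimum degree at least three, where loops are allowed. Then $|E(G)|-|V(G)|=|E(G_0)|-|V(G_0)|\ge|E(G_0)|/3$. Suppose that each edge of $G_0$ is subdivided into at most $2r$ edges. Then $|V(G)|\le|E(G)|\le2r|E(G_0)|$, so $|E(G)|\ge(1+\frac1{6r})|V(G)|$. This contradicts the hypothesis.

So some edge of $G_0$ is subdivided into at least $2r+1$ edges. Delete the interior vertices of this path, apply the induction hypothesis, and add the $(r+1)$st edge of the path to $M$. This edge is at distance at least $r$ from all the remaining vertices. Restoring the path creates no connection of length less than $r$ between them, and $G-M$ is a forest.
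\end{proof}

\section{Spectral Independence for Forests}\label{sec:SI}

This section proves \cref{lem:forest}. We start with an exact formula for the variance of a linear function, valid for arbitrary fugacities. It is a factored form of the sparse inverse of the influence matrix that is used in~\cite{CYYZ}.

Root each component of the forest. Below, $c$ ranges over the children of $v$. Define
\[
R_v=\lambda_v\prod_c\frac1{1+R_c},\qquad p_v=\frac{R_v}{1+R_v},\qquad \ell_v=\log(1+R_v).
\]
The Gibbs distribution can be generated from the roots downward. A vertex $v$ is unoccupied if its parent $v^+$ is occupied, and otherwise it is occupied with probability $p_v$. For a root we set $x_{v^+}=0$. Hence the variables $\xi_v=x_v-p_v(1-x_{v^+})$ are martingale differences, and
\[
\mu_v=p_v(1-\mu_{v^+}),\qquad \E\xi_v^2=\mu_v(1-p_v),\qquad \xi_v=(x_v-\mu_v)+p_v(x_{v^+}-\mu_{v^+}).
\]
Define the nilpotent operator $Q$ by $(Qb)_v=\sum_cp_cb_c$. Then $\sum_vb_v\xi_v=\sum_v(b+Qb)_v(x_v-\mu_v)$, and so
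\begin{equation}\label{eq:variance}
\Var\Bigl(\sum_va_vx_v\Bigr)=\sum_v\mu_v(1-p_v)\,b_v^2,\qquad\text{where } b=\sum_{k\ge0}(-Q)^ka .
\end{equation}
It remains to bound the powers of $Q$ in the operator norm induced by $\|\cdot\|$.

\begin{lemma}\label{lem:powers}
For every $\lambda<\lambda_*$ there is $\rho\in(0,1)$ such that $\|Q^k\|\le24\rho^k$ for all $k\ge0$, on every forest with fugacities in $(0,\lambda]$. Moreover $\|Q\|^2\le\max_v\lambda_v$.
\end{lemma}

\begin{proof}[Proof of \cref{lem:forest}]
Put $K=24/(1-\rho)$, so that $\sum_{k\ge s}\|Q^k\|\le K\rho^s$.

\emph{Part (ii).} Write $|b|^2=\sum_v\mu_v(1-p_v)b_v^2$, and note that $|b|\le\|b\|$. Split $a=\sum_za^z$ into its coordinates, and put
\[
h^z=\sum_{k<s}(-Q)^ka^z,\qquad t^z=\sum_{k\ge s}(-Q)^ka^z,\qquad h=\sum_zh^z,\qquad t=\sum_zt^z.
\]
The vector $h^z$ is supported within distance $s-1$ of $z$. These supports are disjoint, so $|h|^2=\sum_z|h^z|^2$. By \eqref{eq:variance}, the sum to be bounded equals $|h+t|^2-\sum_z|h^z+t^z|^2$.

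We have $|h|\le K\|a\|$ and $|t|\le K\rho^s\|a\|$. So $|h+t|^2$ differs from $|h|^2$ by at most $3K^2\rho^s\|a\|^2$. In the same way, $|h^z+t^z|^2$ differs from $|h^z|^2$ by at most $3K^2\rho^s\|a^z\|^2$. Since $\sum_z\|a^z\|^2=\|a\|^2$, part (ii) follows.

\emph{Part (i).} We use the localization behind the field dynamics~\cite{CFYZ,CE22}. By \eqref{eq:variance} and \cref{lem:powers}, every forest at fugacity $\theta\lambda$, with $0<\theta\le1$, satisfies $\Var(\sum_va_vx_v)\le\eta(\theta)\|a\|^2$. Here we can take $\eta(\theta)=(1-\sqrt{\theta\lambda})^{-2}$ if $\theta\lambda\le1/4$, and $\eta(\theta)=K^2$ otherwise.

Obtain $Y$ from $X$ by keeping each element independently with probability $1-\theta$. Given $Y=y$, the set $X\setminus y$ follows the hard-core model at fugacity $\theta\lambda$ on the forest obtained by deleting $y$ and its neighbors. For an independent set $y$ define
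\[
Z_y=\sum_{I\supseteq y}\mu(I)\theta^{|I\setminus y|},\qquad f_y=\frac1{Z_y}\sum_{I\supseteq y}\mu(I)\theta^{|I\setminus y|}f(I).
\]
Then $\Pr(Y=y)=(1-\theta)^{|y|}Z_y$, and
\[
\Lambda(\theta):=\E\,\Var(f\mid Y)=\E f^2-\sum_y(1-\theta)^{|y|}Z_yf_y^2 .
\]
Let $v$ range over the vertices that can be added to $y$. Differentiation in $\theta$ gives $Z_y'=\sum_vZ_{y+v}$ and $(Z_yf_y)'=\sum_vZ_{y+v}f_{y+v}$. Hence
\[
\Lambda'(\theta)=\sum_y(1-\theta)^{|y|}\sum_vZ_{y+v}(f_{y+v}-f_y)^2 .
\]
In particular $\Lambda(0)=0$ and $\Lambda'(0)=\Dir(f)$, while $\Lambda(1)=\Var f$.

Given $Y=y$, the vertex $v$ has marginal $m_v=\theta Z_{y+v}/Z_y$, and $\Cov(f,x_v\mid Y=y)=m_v(f_{y+v}-f_y)$. So \eqref{eq:dual} gives $\theta\Lambda'(\theta)\le\eta(\theta)\Lambda(\theta)$. For nonconstant $f$ we integrate the derivative of $\log(\Lambda(\theta)/\theta)$ and obtain
\[
\Var f\le\exp\Bigl(\int_0^1\frac{\eta(\theta)-1}{\theta}\,d\theta\Bigr)\Dir(f).
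\]
The integral is finite because $\eta(\theta)-1=O(\sqrt\theta)$, and it depends only on $\lambda$.
\end{proof}

We prove \cref{lem:powers} with a potential function, as in the analysis of correlation decay~\cite{LLY13}. The potential is nearly linear. Its small correction uses the fact that the number of children is an integer. For $\ell>0$ put
\[
p(\ell)=1-e^{-\ell},\qquad S(\ell)=\log\frac{\lambda_*}{e^\ell-1}.
\]

\begin{lemma}\label{lem:potential}
There is a function $\Psi$ with $0.98\,\ell\le\Psi(\ell)\le\ell$ and the following property. If $\ell\ge0.1$, and $t_1,\dots,t_k>0$ satisfy $\sum_it_i\le S(\ell)$, then $p(\ell)^2\sum_i\Psi(t_i)\le\Psi(\ell)$.
\end{lemma}

\begin{proof}[Proof of \cref{lem:powers}]
Let $\delta=\log(\lambda_*/\lambda)>0$ and $\rho^2=\max\{0.6,\,12/(12+\delta)\}$. The recursion for $R_v$ gives $\sum_c\ell_c=\log(\lambda_v/R_v)\le S(\ell_v)-\delta$. Put $\Sigma_v=\sum_c\Psi(\ell_c)$. We claim that
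\begin{equation}\label{eq:contract}
p_v^2\,\Sigma_v\le\rho^2\,\Psi(\ell_v).
\end{equation}
If $\ell_v<0.1$, then $p_v^2\Sigma_v\le\ell_v^2\log(16/\ell_v)\le0.51\,\ell_v\le0.6\,\Psi(\ell_v)$. If $\ell_v\ge0.1$, apply \cref{lem:potential} to the numbers $\ell_c$ together with $\delta$. This gives $p_v^2(\Sigma_v+\delta/2)\le\Psi(\ell_v)$. Since $\Sigma_v\le S(0.1)<6$, the claim follows.

Let $w_v=p_v^2/\Psi(\ell_v)$. By the Cauchy--Schwarz inequality and \eqref{eq:contract},
\[
w_v(Qb)_v^2\le w_v\Sigma_v\sum_cw_cb_c^2\le\rho^2\sum_cw_cb_c^2 .
\]
So $Q$ has norm at most $\rho$ with respect to the weights $w$. We have $p_v\le\ell_v\le(1+\lambda)p_v$ and $p_v/(1+\lambda)\le\mu_v\le p_v$. Hence $w_v/\mu_v$ lies between $1/(1+\lambda)$ and $2(1+\lambda)$. It follows that $\|Q^k\|\le\sqrt2(1+\lambda)\rho^k\le24\rho^k$.

For the last assertion, apply the Cauchy--Schwarz inequality with the weights $\mu$ instead, and note that
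\[
\mu_v\sum_c\frac{p_c^2}{\mu_c}=\frac{\mu_v}{1-\mu_v}\sum_cp_c\le R_v\sum_c\ell_c=\lambda_ve^{-\sum_c\ell_c}\sum_c\ell_c\le\lambda_v.\qedhere
\]
\end{proof}

\begin{proof}[Proof of \cref{lem:potential}]
Let $\ell_*=-\log(1-1/\sqrt5)=0.59278\ldots$. Then $p(\ell_*)^2=1/5$, and $S(\ell_*)=5\ell_*$ by the definition of $\lambda_*$. Define
\begin{gather*}
\ell_1=\log\tfrac{15}8=0.6286\ldots,\qquad \ell_0=S(\ell_1)-4\ell_1=0.371\ldots,\\
\alpha=\ell_*-\tfrac{5+3\sqrt5}{20}=0.00737\ldots,\qquad \gamma=\alpha/\ell_0=0.0198\ldots,\qquad \beta=\gamma\ell_1-\alpha=0.0051\ldots,
\end{gather*}
and let $\Psi$ be the continuous function
\[
\Psi(\ell)=\begin{cases}(1-\gamma)\ell&\text{if }\ell\le\ell_0,\\ \ell-\alpha&\text{if }\ell_0\le\ell\le\ell_1,\\ (1-\gamma)\ell+\beta&\text{if }\ell\ge\ell_1.\end{cases}
\]
For all $\ell$ we have $(1-\gamma)\ell\le\Psi(\ell)\le\min\{\ell,(1-\gamma)\ell+\beta\}$. Also $\Psi(\ell)\le\ell-\alpha$ for $\ell\ge\ell_0$, and $\Psi(\ell)\ge\ell-\alpha$ for $\ell\le\ell_1$.

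If at least five of the $t_i$ exceed $\ell_0$, then $\sum_i\Psi(t_i)\le S(\ell)-5\alpha$. Otherwise $\sum_i\Psi(t_i)\le(1-\gamma)S(\ell)+4\beta$. The first bound minus the second equals $\gamma(S(\ell)-S(\ell_1))$, and $S$ is decreasing. So it suffices to prove
\begin{align}
\Psi(\ell)/p(\ell)^2&\ge S(\ell)-5\alpha&&\text{for }0.1\le\ell\le\ell_1,\label{eq:left}\\
\Psi(\ell)/p(\ell)^2&\ge(1-\gamma)S(\ell)+4\beta&&\text{for }\ell\ge\ell_1.\label{eq:right}
\end{align}
For real $\sigma$ let $F_\sigma(\ell)=(\ell-\sigma)/p(\ell)^2-S(\ell)$. Since $p'=1-p$ and $S'=-1/p$,
\[
F_\sigma'(\ell)=\frac{1-p(\ell)}{p(\ell)^3}\bigl(g(\ell)+2\sigma\bigr),\qquad\text{where }g(\ell)=2e^\ell+e^{-\ell}-3-2\ell .
\]
The function $g$ is convex, with $g(0.1)=-0.084\ldots$ and $g(\ell_1)=0.026\ldots$. By the choice of $\alpha$, we have $g(\ell_*)=-2\alpha$ exactly.

Thus $g+2\alpha$ is nonpositive on $[0.1,\ell_*]$ and nonnegative on $[\ell_*,\infty)$. So $F_\alpha(\ell)\ge F_\alpha(\ell_*)=-5\alpha$ for all $\ell\ge0.1$, which proves \eqref{eq:left}.

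At $\ell=\ell_1$ the inequalities \eqref{eq:left} and \eqref{eq:right} coincide. For $\ell\ge\ell_1$, inequality \eqref{eq:right} reads $(1-\gamma)F_\sigma(\ell)\ge4\beta$ with $\sigma=-\beta/(1-\gamma)>-0.006$. In this range $g(\ell)+2\sigma\ge g(\ell_1)-0.012>0$. So $F_\sigma$ is increasing there, and \eqref{eq:right} follows.
\end{proof}

\section{Hardness at and above the Threshold}\label{sec:hard}

We now prove \cref{thm:hard}, so fix $\lambda\ge\lambda_*$. The construction has three parts: a tree with large variance, a gadget with two phases built from many such trees, and long paths that carry the interactions.

Let $T_h$ be the complete $5$-ary tree of height $h\ge1$, and let $D=5^h$ be its number of leaves. Give the leaves fugacity $R_*=1/(\sqrt5-1)<1$, and give all other vertices fugacity $\lambda_*=R_*(1+R_*)^5$. Then $R_v=R_*$ and $p_v=p_*:=1/\sqrt5$ for every $v$. Let $\pi$ be the law of the states of the leaves, and let $Y$ be the number of occupied leaves.

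Apply \eqref{eq:variance} to $Y$. At each of the $5^{h-k}$ vertices of height $k$ we get $b_v=(-\sqrt5)^k$. Also $\mu_v(1-p_v)\ge p_*(1-p_*)^2>1/8$. Therefore
\begin{equation}\label{eq:amplify}
\Var Y\ge(h+1)D/8 .
\end{equation}

Take an even number $N$ of copies of $T_h$, and call their $L=ND$ leaves \emph{ports}. For a configuration $x\in\{0,1\}^L$ of the ports, let $m(x)$ be the fraction of ones. Given $\kappa>0$, $t\in\mathbb R$ and a perfect matching $\Pi$ of the ports, define
\[
W(x)=\pi^{\otimes N}(x)\;e^{tLm(x)}\prod_{uv\in\Pi}e^{\kappa x_ux_v}.
\]
For a set $A$ of configurations write $W(A)=\sum_{x\in A}W(x)$. The main lemma says that every attraction $\kappa>0$, however weak, can produce phase coexistence.

\begin{lemma}\label{lem:gadget}
For every $\kappa>0$ there are a height $h$, a number $t\in(-\kappa,0)$, a continuous function $\Phi$ on $[0,1]$ with maximum $\Phi^*$, and a matching $\Pi$ for each even $N$, such that the following hold as $N\to\infty$.
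\begin{enumerate}
\item[(i)] The smallest and largest maximizers $m_-,m_+$ of $\Phi$ are distinct, and $\Phi(m_*)<\Phi^*$ for some $m_*\in(m_-,m_+)$.
\item[(ii)] $W(m=i/L)\le\exp\bigl(L(\Phi(i/L)+o(1))\bigr)$, uniformly in $0\le i\le L$.
\item[(iii)] $W(|m-m_\pm|\le\eta)\ge\exp\bigl(L(\Phi^*-o(1))\bigr)$ for each sign and each fixed $\eta>0$.
\end{enumerate}
\end{lemma}

Two elementary devices turn such weights into a hard-core model with the single fugacity $\lambda$.

\paragraph{Links.}
A \emph{$(k,z)$-link} between $u$ and $v$ is a path with $k$ new interior vertices, each of fugacity $z\in(0,1]$. Let $Z_{-1}=Z_0=1$ and $Z_k=Z_{k-1}+zZ_{k-2}$. Summing over the interior gives the weight $Z_{k-x_u-x_v}$. By induction, $Z_kZ_{k-2}-Z_{k-1}^2=(-1)^{k+1}z^k$. So this weight equals
\begin{equation}\label{eq:link}
Z_k\,\beta^{x_u+x_v}e^{\vartheta x_ux_v},\qquad\text{where }\ \beta=\frac{Z_{k-1}}{Z_k}\ge\frac1{1+z},\quad e^{\vartheta}=1+\frac{(-1)^{k+1}z^k}{Z_{k-1}^2}.
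\end{equation}
The coupling $\vartheta$ is positive for odd $k$ and negative for even $k$. For fixed $k$ it tends to $0$ as $z\to0$.

\paragraph{Tuning.}
Attach to a vertex $v$ the center of a star with $q$ leaves, with all fugacities equal to $\lambda$. Summing over the star multiplies all weights by $(1+\lambda)^q+\lambda$, and divides the fugacity of $v$ by $1+\lambda(1+\lambda)^{-q}$. The latter factor tends to $1$ as $q\to\infty$. So for every $\xi>0$, a suitable number of such stars realizes any prescribed fugacity in $(0,\lambda]$ within a factor $e^{\pm\xi}$. The stars depend only on $\lambda$, on $\xi$ and on the prescribed value.

\medskip
We prove the theorem next, and return to \cref{lem:gadget} afterwards.

\begin{proof}[Proof of \cref{thm:hard}]
Fix an odd integer $k>2/\eps$. Let $\kappa>0$ be the coupling of a $(k,1)$-link, and apply \cref{lem:gadget}. Put $\bar m=(m_++m_-)/2$ and $w=(m_+-m_-)/2$.

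Every graph that we build consists of copies of $T_h$, links with at least $k$ interior vertices, and tuning stars. Each cycle contains a whole link, so the girth exceeds $k$. A subgraph with $n'$ vertices contains at most $n'/k$ whole links, and it becomes a forest when one edge of each is deleted. So the maximum average degree is at most $2+2/k<2+\eps$.

\emph{Part (a).} There is an absolute constant $\gamma_0>0$ such that it is NP-hard to estimate the maximum cut of an $n$-vertex $3$-regular graph $\Gamma$ within $\gamma_0n$, by Berman and Karpinski~\cite{BK99}. We choose constants in the following order. None of them depends on $\Gamma$.
\begin{itemize}
\item Let $\eta=\gamma_0w^2/4$ and $d=\lceil\eta^{-2}\rceil$.
\item Let $c_0>0$ be such that $\Phi(m)\le\Phi^*-c_0$ whenever $|m-\bar m|\ge w+\eta$.
\item Let $-j<0$ be the coupling of a $(k+1,z)$-link, and put $\omega=jd$. Choose $z$ so small that $3\omega\le c_0$ and $e^{3\omega}(1+z)^{3d}\le2$.
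\item Let $N$ be large.
\end{itemize}
Fix a $d$-regular bipartite multigraph $B$ with $L$ vertices on each side, such that
\begin{equation}\label{eq:expander}
\Bigl|\frac1{dL}\sum_{(u,v)\in B}x_uy_v-m(x)m(y)\Bigr|\le\eta\qquad\text{for all }x,y\in\{0,1\}^L .
\end{equation}
A union of $d$ independent random perfect matchings has this property with positive probability. Indeed, by Hoeffding's bound for sampling without replacement~\cite{Hoe63}, each of the $4^L$ pairs $(x,y)$ fails with probability at most $2e^{-2\eta^2dL}\le2e^{-2L}$.

Take one gadget for each vertex of $\Gamma$, orient the edges of $\Gamma$ arbitrarily, and define
\[
\widehat Z=\sum_{x^1,\dots,x^n}\ \prod_iW(x^i)\prod_{ii'\in E(\Gamma)}\ \prod_{(u,v)\in B}e^{-j(x^i_u-\bar m)(x^{i'}_v-\bar m)} .
\]
Write $s_i=m(x^i)-\bar m\in[-1,1]$. By \eqref{eq:expander} and the regularity of $B$, the edge $ii'$ contributes a factor $\exp(\omega L(-s_is_{i'}\pm\eta))$. Let $\mathrm{OPT}=w^2\bigl(2\,\cut(\Gamma)-3n/2\bigr)$. By multilinearity, $\mathrm{OPT}$ is the maximum of $-\sum_{ii'}s_is_{i'}$ over $[-w,w]^n$. We claim that
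\begin{equation}\label{eq:ideal}
\Bigl|\frac1L\log\widehat Z-n\Phi^*-\omega\,\mathrm{OPT}\Bigr|\le5\omega\eta n .
\end{equation}

For the lower bound, take signs $\sigma_i$ that give a maximum cut, and keep only the terms with $|s_i-\sigma_iw|\le\eta$ for all $i$. Each of the $3n/2$ edges loses at most $3\omega\eta$. So \cref{lem:gadget}(iii) gives
\[
\frac1L\log\widehat Z\ge n(\Phi^*-o(1))+\omega\,\mathrm{OPT}-4.5\,\omega\eta n .
\]

For the upper bound, fix one of the $(L+1)^n$ possible vectors $(s_i)$ and use \cref{lem:gadget}(ii). Move each $s_i$ to the nearest point of $[-w,w]$. If $|s_i|\le w+\eta$, this changes $\omega\sum_{ii'}s_is_{i'}$ by at most $3\omega\eta$. Otherwise the change is at most $3\omega\le c_0$, and this is paid for by $\Phi(\bar m+s_i)\le\Phi^*-c_0$. Adding the error $\omega\eta$ for each edge, we get
\[
\frac1L\log\widehat Z\le n(\Phi^*+o(1))+\omega\,\mathrm{OPT}+4.5\,\omega\eta n .
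\]
The $o(1)$ terms do not depend on $\Gamma$. So \eqref{eq:ideal} holds once $N$ is a large enough constant.

We now realize $\widehat Z$. Start with the $nN$ copies of $T_h$. Insert a $(k,1)$-link for each pair in each copy of $\Pi$, and a $(k+1,z)$-link for each edge in each copy of $B$. Every port is the end of one link of the first kind and $3d$ links of the second kind. Let $\beta_1$ and $\beta_2$ be the corresponding values of $\beta$ in \eqref{eq:link}. Change the fugacity of each port to
\[
R_*\,e^{t}\,e^{3\omega\bar m}\,\beta_1^{-1}\beta_2^{-3d}\le4<\lambda .
\]
The resulting graph $G'$ has $O(n)$ vertices, and its fugacities take finitely many values in $(0,\lambda]$. By \eqref{eq:link}, its partition function is $e^{C_1n}\widehat Z$ for a constant $C_1$.

Finally, tune all fugacities with a constant precision $\xi$ such that $\xi|V(G')|\le\omega\eta Ln$. This gives a graph $G$ with $O(n)$ vertices, bounded degree and uniform fugacity $\lambda$. For a constant $C_2$, it satisfies
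\[
\bigl|\log Z_G-C_2n-2\omega w^2L\,\cut(\Gamma)\bigr|\le6\omega\eta Ln .
\]
Suppose that we know $Z_G$ within a factor $e^{\omega\eta Ln}$. Allow a further error of $\omega\eta Ln$ for replacing the constants by fixed rationals. Then we obtain $\cut(\Gamma)$ within $4\eta n/w^2=\gamma_0n$. This proves (a).

\emph{Part (b).} Use a single gadget with only the $(k,1)$-links, give the ports fugacity $R_*e^t/\beta_1$, and let $N\to\infty$. This graph $G'$ has $O(L)$ vertices, and the law of its ports is proportional to $W$. It is bipartite, because each link is a path of even length between two leaves.

Let $c_1=\Phi^*-\Phi(m_*)>0$. By \cref{lem:gadget}, the events $\{m>m_*\}$ and $\{m\le m_*\}$ both have probability $e^{-o(L)}$. The event $\{|m-m_*|\le1/L\}$ has probability at most $e^{-c_1L+o(L)}$. Tune the fugacities with a constant precision $\xi$ such that $2\xi|V(G')|\le c_1L/4$. This changes each probability by a factor of at most $e^{c_1L/4}$, and the new graph is bipartite with $O(L)$ vertices and bounded degree. For $f=\one\{m>m_*\}$ we obtain $\Var f/\Dir(f)\ge e^{c_1L/2-o(L)}$. Part (b) follows from \eqref{eq:relax}.
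\end{proof}

It remains to construct the two phases.

\begin{proof}[Proof of \cref{lem:gadget}]
For $m\in[0,1]$ define
\[
I(m)=\sup_{s\in\mathbb R}\Bigl\{sm-\frac1D\log\E e^{sY}\Bigr\},\qquad
\varphi(m)=\frac12\max_\tau\bigl\{\kappa\,\tau(1,1)+\HH(\tau)\bigr\}-\HH(m),
\]
where $\tau$ ranges over the laws on $\{0,1\}^2$ whose two marginals are $\mathrm{Ber}(m)$. Both functions are continuous on $[0,1]$ and smooth on $(0,1)$. We will take $\Phi=\Phi_t$ for a suitable $t$, where $\Phi_t(m)=\varphi(m)-I(m)+tm$.

\emph{Choice of $h$ and $t$.} Let $m_*=\E Y/D$, which lies in $[p_*(1-p_*),p_*]$ for every $h$. The rate function $I$ is convex and $I'(m_*)=0$. By \eqref{eq:amplify},
\[
I''(m_*)=D/\Var Y\le8/(h+1).
\]
For $0<m<1$, the maximizer in the definition of $\varphi$ is $\tau(x,x')\propto y^{x+x'}e^{\kappa xx'}$. Here $y>0$ is determined by $\frac m{1-m}=y\,\frac{1+e^\kappa y}{1+y}$, so $dy/dm>0$. We get $\varphi(m)=\frac12\log(1+2y+e^\kappa y^2)-m\log y-\HH(m)$, and hence
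\[
\varphi'(m)=\log\frac m{1-m}-\log y=\log\frac{1+e^\kappa y}{1+y}\in(0,\kappa).
\]
In particular $\varphi''>0$ on $(0,1)$. Since $\varphi$ does not depend on $h$, we can fix $h$ so that $\varphi''(m_*)>I''(m_*)$. Then $m_*$ is not a maximizer of $\Phi_t$ for any $t$.

For $t=0$, the function $\Phi_t$ has positive derivative on $(0,m_*]$. For $t=-\kappa$, it has negative derivative on $[m_*,1)$. So $\max_{[m_*,1]}\Phi_t-\max_{[0,m_*]}\Phi_t$ is positive at $t=0$ and negative at $t=-\kappa$. By continuity it vanishes at some $t\in(-\kappa,0)$. For this $t$ there are maximizers on both sides of $m_*$, which proves (i).

\emph{Upper bound.} Let $m=i/L$ and let $\Pi$ be uniformly random. For a fixed $x$ with $i$ ones, the expectation of $\prod_{uv\in\Pi}e^{\kappa x_ux_v}$ equals its average over all such $x$ for a fixed $\Pi$. Order each of the $L/2$ pairs, and group the configurations by the empirical law $\tau$ of $(x_u,x_v)$. There are at most $(L+1)^3$ groups, and each has size at most $e^{L\HH(\tau)/2}$. Symmetrizing $\tau$ preserves $\tau(1,1)$, does not decrease $\HH(\tau)$, and makes both marginals $\mathrm{Ber}(m)$. Since $\binom Li\ge e^{L\HH(m)}/(L+1)$, the average is at most $(L+1)^4e^{L\varphi(m)}$.

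By the Chernoff bound, the $\pi^{\otimes N}$-probability of exactly $i$ ones is at most $e^{-LI(m)}$. Hence $\E_\Pi W(m=i/L)\le(L+1)^4e^{L\Phi(i/L)}$. By Markov's inequality and a union bound, some $\Pi$ satisfies $W(m=i/L)\le(L+1)^6e^{L\Phi(i/L)}$ for all $i$. Fix this $\Pi$. This proves (ii).

\emph{Lower bound.} The leaves of $T_h$ lie on one side of its bipartition. If we flip the states on the other side, the hard-core weight becomes log-supermodular. So its marginal $\pi$ is log-supermodular. The factors $e^{\kappa x_ux_v}$ are log-supermodular too.

Fix $s\in\mathbb R$ and $m\in(0,1)$. We apply \cref{lem:bethe} to $\sum_xW(x)e^{sLm(x)}$, with the law $\mathrm{Ber}(m)$ at every port. The ports contribute $L((t+s)m+\HH(m))$. On each tree we use the tilt $\tau_B\propto\pi e^{\theta Y}$ for which $Y$ has mean $Dm$. By symmetry all its marginals are $\mathrm{Ber}(m)$, and $\KL(\tau_B\|\pi)=DI(m)$. So each tree contributes $-DI(m)-D\HH(m)$. On each pair of $\Pi$ we use the maximizer $\tau$ above, which contributes $2\varphi(m)$. Adding up, and using continuity at the endpoints,
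\begin{equation}\label{eq:lower}
\sum_xW(x)e^{sLm(x)}\ge\exp\bigl(L(\Phi(m)+sm)\bigr)\qquad\text{for all }s\in\mathbb R,\ m\in[0,1].
\end{equation}

Fix $\eta>0$. Choose $c_0>0$ such that $\Phi\le\Phi^*-c_0$ outside $(m_--\eta,m_++\eta)$, and let $0<s<c_0/2$. Use \eqref{eq:lower} at $m=m_+$. By (ii), the terms with $m(x)<m_+-\eta$ sum to at most $\exp(L(\Phi^*+sm_+-s\eta+o(1)))$. The terms with $m(x)>m_++\eta$ sum to at most $\exp(L(\Phi^*-c_0/2+o(1)))$. Both sums are negligible compared with the right side of \eqref{eq:lower}. So for large $N$,
\[
W(|m-m_+|\le\eta)\ge\tfrac12\,e^{L(\Phi^*-s)} .
\]
The same argument with $-s$ in place of $s$ gives this bound for $m_-$. Since $s$ can be arbitrarily small, (iii) follows.
\end{proof}

\section{Proof of \texorpdfstring{\cref{cor:main}}{the Corollary}}\label{sec:cor}

\begin{proof}[Proof of \cref{cor:main}]
We begin with (c). Since $\min_I\mu(I)\ge e^{-O(n)}$, \cref{thm:fast} and \eqref{eq:mix} give $\Tmix=O(n^2)$.

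For bounded degrees, note that pinning vertices leaves a hard-core model on an induced subgraph, whose maximum average degree is no larger. On each such subgraph, \eqref{eq:poincare} applied to linear functions gives $\Var(\sum_va_vx_v)=O(\sum_va_v^2\Var\,x_v)$. This is spectral independence with a constant bound under all pinnings. The nonzero marginals are bounded below in terms of $\lambda$ and the maximum degree. By Chen, Liu and Vigoda~\cite[Theorem~1.12]{CLV21}, these two properties imply $\Tmix=O(n\log n)$ on graphs of bounded degree.

For (a), let $\lambda<\lambda_*$. The ratio $Z_{G-v}/Z_G=1-\mu_v$ is at least $1/(1+\lambda)$, so by (c) it can be estimated by sampling. Deleting the vertices one at a time and multiplying the estimates gives an FPRAS, as in~\cite{JVV}. For $\lambda\ge\lambda_*$, an FPRAS for any $\eps>0$ would imply $\mathrm{NP}=\mathrm{RP}$, by \cref{thm:hard}(a).

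For (b), the case $\lambda<\lambda_*$ is part of \cref{thm:fast}. For $\lambda\ge\lambda_*$, realize the fugacities of $T_h$ by tuning. The result is a tree. If the precision is high enough, then $\Var Y\ge(h+1)D/9$ by \eqref{eq:amplify}, while $\Dir(Y)=\E Y\le D$. By \eqref{eq:relax} we get $\Trelax\ge(h+1)n/9$, and $h$ is arbitrary.
\end{proof}

\end{document}
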